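\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\proof}{\par\noindent{\bf Proof}\ \ }
\newcommand{\proofbox}{\hfill$\Box$\par\medskip}
\newcommand{\reg}{{\rm reg}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\ms}{\mathop{\rm min\,spec}}
\newcommand{\cs}{{\cal S}}
\newcommand{\bH}{{\bf H}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Dynamical Form of Alon's Second Eigenvalue Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take any $d$-regular graph on $n$ vertices whose girth is much larger than
$\log\log n$, and switch random pairs of edges, each edge at rate one. We
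determine the second eigenvalue at every time $t$. If it starts at
$\mu+(d-1)/\mu$ with $\mu\ge\sqrt{d-1}$, then $\mu$ decays like $e^{-t}$ until it
reaches $\sqrt{d-1}$, where it stops. Hence every such graph, connected or not,
satisfies Alon's bound $2\sqrt{d-1}+o(1)$ at time $\frac12\log(d-1)$, while a
fraction $1/\sqrt{d-1}$ of its edges are still untouched. This time is sharp.

For graphs formed from permutations we determine the norm of every
non-commutative polynomial. The effect of the switchings is to tensor the initial
representation with the representation attached to Haagerup's function
$e^{-t|w|}$. Friedman's theorem and the strong convergence theorem of Bordenave
and Collins follow by starting at equilibrium. The proof is short, and uses
neither of these theorems.
\end{abstract}

\section{Introduction}

Fix $d\ge3$. For a $d$-regular graph, $G$, on $n$ vertices, let
$d=\lambda_1(G)\ge\cdots\ge\lambda_n(G)$ be its adjacency eigenvalues. Alon
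\cite{alon} conjectured, and Friedman \cite{friedman} proved, that most such
graphs have $\lambda_2\le2\sqrt{d-1}+o(1)$. The Alon--Boppana bound \cite{nilli}
says that $\lambda_2\ge2\sqrt{d-1}-o(1)$ for all of them.

Friedman's theorem concerns a graph all of whose edges are random. Here we ask
how much of this randomness is needed, and what the spectrum looks like when
there is not enough. We start from a graph chosen by an adversary and randomize
it gradually.

To {\em switch} two directed edges $(x,x')$ and $(y,y')$ is to replace them with
$(x,y')$ and $(y,x')$. In the {\em switch chain} on simple $d$-regular graphs,
each ordered pair of directed edges is switched at rate $1/(4nd)$; a switching
that would not give a simple graph is ignored. By time $t$ there have been about
$tnd/4$ switchings, and a given edge is untouched with probability about
$e^{-t}$. The uniform measure is stationary, but it takes a time of order at
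least $\log n$ to approach it. We look at bounded times.

The initial graph must be restricted in some way, since a small connected
component may never be touched.

\begin{definition}\label{de:untangled}
A sequence of $d$-regular graphs, indexed by the number of vertices, $n$, is
{\em untangled} if there are $R_n$ with $R_n/\log\log n\to\infty$ such that every
ball of radius $R_n$ contains at most one cycle, and at most $n^{1/3}$ of these
balls contain a cycle.
\end{definition}
Graphs of girth $\gg\log\log n$ are untangled. No expansion is assumed. The order
$\log\log n$ cannot be lowered (Proposition~\ref{pr:girth}).

Let $F(\mu)=\mu+(d-1)/\mu$, and define $\mu(G)\in[\sqrt{d-1},d-1]$ by
$$
F\bigl(\mu(G)\bigr)=\max\bigl(\lambda_2(G),2\sqrt{d-1}\,\bigr).
$$
When $\lambda_2>2\sqrt{d-1}$, this is the non-backtracking eigenvalue that
corresponds to $\lambda_2$.

\begin{theorem}\label{th:graphs}
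Let $G_t$ be the switch chain started from an untangled sequence, $G_0$. For each
fixed $t>0$, as $n\to\infty$,
$$
\lambda_2(G_t)-F\Bigl(\max\bigl(e^{-t}\mu(G_0),\sqrt{d-1}\,\bigr)\Bigr)\to0
\quad\mbox{in probability.}
$$
The same holds with $-\lambda_n$ in place of $\lambda_2$, here and in the
definition of $\mu$.
\end{theorem}

So $(nd/8)\log(d-1)$ random switchings bring every untangled graph to Alon's
bound. No smaller constant will do when $G_0$ is disconnected. If $G_0$ is
already within $\epsilon$ of Alon's bound, then $O(\sqrt\epsilon\,n)$ switchings
suffice.

Next consider graphs formed from permutations. Let $\Pi$ be an alphabet of $d$
letters with an involution $s\mapsto s^{-1}$, which may have fixed points. Let
$\Gamma$ be the group generated by $\Pi$ with the relations $ss^{-1}=e$. Its
Cayley graph is the $d$-regular tree; we write $|w|$ for word length and $\reg$
for the left regular representation. An {\em action} is a homomorphism
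$U\colon\Gamma\to S_n$ such that $U(s)$ has no fixed point when $s=s^{-1}$. Its
graph has an edge labelled $s$ from each $x$ to $U(s)x$; loops and multiple edges
are allowed. Let $U^\circ$ be the representation of $\Gamma$ on the vectors in
$\C^n$ orthogonal to the constants.

In the {\em labelled switch chain}, each ordered pair of directed edges with the
same label is switched at rate $1/(4n)$; nothing happens if the two are equal or
opposite. For $s\ne s^{-1}$ this just multiplies $U(s)$ by random transpositions.
The stationary measures include Friedman's models of $d/2$ random permutations
and of $d$ random perfect matchings.

Haagerup \cite{haagerup} showed that $w\mapsto u^{|w|}$ is positive definite for
$0\le u\le1$. Let $\pi_u$ be the associated representation of Pytlik and Szwarc
\cite{ps}, which we recall in Section~2.

\begin{theorem}\label{th:strong}
Let $U_t$ be the labelled switch chain started from actions, $U_0$, whose graphs
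are untangled. Fix $t>0$, an integer $k$, and $p\in M_k(\C)\otimes\C[\Gamma]$.
Then
$$
\bigl\|p(U_t^\circ)\bigr\|-\bigl\|p(\pi_{e^{-t}}\otimes U_0^\circ)\bigr\|\to0
\quad\mbox{in probability.}
$$
Theorem~\ref{th:graphs} also holds for the graphs of the $U_t$.
\end{theorem}

\begin{corollary}\label{co:threshold}
If $t\ge\frac12\log(d-1)$, then for every untangled $U_0$ and every $p$ we have
$\|p(U_t^\circ)\|\to\|p(\reg)\|$ in probability; that is, $U_t^\circ$ converges
strongly to the regular representation. For each smaller $t$ this fails whenever
$U_0$ is intransitive.
\end{corollary}

A uniformly random graph or action is untangled with high probability, and stays
uniform under the chain. So the theorems above contain Alon's conjecture, and
also the theorem of Bordenave and Collins \cite{bc} that independent random
permutations converge strongly.

For uniformly random graphs there are other proofs of Friedman's theorem, by
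Bordenave \cite{bordenave}, Huang and Yau \cite{hy}, and Chen, Garza-Vargas,
Tropp and van Handel \cite{cgtv}. Huang, McKenzie and Yau \cite{hmy} have found
the limiting distribution of $\lambda_2$. In the uniform case our result is
weaker than these quantitatively: we obtain neither Friedman's exponent for the
failure probability nor the size of the $o(1)$. What is new, as far as we know,
is the arbitrary initial graph and the exact evolution of its spectrum.

Several earlier results have a deterministic ingredient. Mohanty, O'Donnell and
Paredes \cite{mop} treat random signings of a fixed graph, under a hypothesis
similar to Definition~\ref{de:untangled}. Allen-Zhu et al.\ \cite{allenzhu} show
that random switchings produce an expander when the degree grows with $n$.
Collins, Dahlqvist and Kemp \cite{cdk} prove strong convergence for unitary
Brownian motion together with deterministic matrices, which is a continuous
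relative of Theorem~\ref{th:strong}. When $G_0$ has a few planted communities,
the threshold $e^{-t}\mu=\sqrt{d-1}$ is the Kesten--Stigum threshold, familiar
from \cite{blm}. Our $G_0$ may have $n^{1-o(1)}$ eigenvalues outside
$[-2\sqrt{d-1},2\sqrt{d-1}]$.

Our method is as follows. We place a barrier outside the spectrum, move it inward
at exactly the predicted speed, and follow the trace of a high power of the
resolvent at the barrier. In a graph with few short cycles, eigenvectors with
outlying eigenvalues are very small at each vertex. So a switching acts on them
as a first order perturbation, whose coefficient can be computed on the tree. On
averaging over the switchings, this term cancels the motion of the barrier.

The ingredients have their own history. Barrier potentials of this kind go back
to Batson, Spielman and Srivastava \cite{bss}. Switchings were combined with
resolvents in \cite{bhky,bhy,hy}, and moving the spectral parameter along a
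characteristic is standard for Dyson Brownian motion (see \cite{al}). The normal
form in Section~3 is a matrix version of the Ihara--Bass formula; compare
\cite{lehner,wf,bc}.

The paper is organized as follows. Section~2 recalls the facts that we quote.
Section~3 puts linear polynomials in a normal form, and computes them in
$\pi_u\otimes\rho$. Section~4 shows that the chain creates no tangles. Section~5
analyzes one switching, and Section~6 proves the barrier lemma. Section~7
finishes the proofs of the main theorems, and Section~8 contains closing remarks.

\section{Background and Terminology}

For a self-adjoint operator, $X$, we write $\ms X$ for the bottom of its
spectrum. A {\em pencil} is an element
$$
H=a_e\otimes1+\sum_{s\in\Pi}a_s\otimes s,\qquad
a_e=a_e^*,\quad a_{s^{-1}}=a_s^*,
$$
with coefficients in $M_k(\C)$. It can be evaluated in a unitary representation,
$\sigma$, or on a $\Pi$-labelled graph, $G$; we write $H(\sigma)$ or $H(G)$. If
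$k=1$ and all $a_s$ equal the same real number, then $H(G)$ needs no labels. We
treat the two chains together, using only such pencils for the unlabelled one.
A {\em class} means the set of directed edges with a given label, or, for the
unlabelled chain, the set of all directed edges. In both chains an ordered pair
from a class of size $N$ is switched at rate $1/(4N)$.

For $0\le u\le1$ and $v=\sqrt{1-u^2}$, define $\pi_u$ on $\ell^2(\Gamma)$ by
$$
\pi_u(s)\delta_e=u\delta_e+v\delta_s,\qquad
\pi_u(s)\delta_{s^{-1}}=v\delta_e-u\delta_s,
$$
and $\pi_u(s)\delta_w=\delta_{sw}$ for all other $w$. These operators are
unitary, and $\pi_u(s^{-1})=\pi_u(s)^{-1}$. By induction on $|w|$, the vector
$\pi_u(w)\delta_e$ is $u^{|w|}\delta_e$ plus a combination of the $\delta_{w'}$
with $w'$ a nonempty prefix of $w$. Hence
\begin{equation}\label{eq:haagerup}
\ip{\delta_e}{\pi_u(w)\delta_e}=u^{|w|},
\end{equation}
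and $\delta_e$ is cyclic if $u<1$.

Away from $e$, the representation $\pi_u$ agrees with $\reg$. So for any nonzero
unitary representation, $\rho$, a finitely supported test vector for $\reg$ can
be translated far from $e$ and used in $\pi_u\otimes\rho$. This gives
\begin{equation}\label{eq:contains}
\|p(\pi_u\otimes\rho)\|\ge\|p(\reg)\|,\qquad
\ms H(\pi_u\otimes\rho)\le\ms H(\reg).
\end{equation}

We use the following standard facts. A representation, $\sigma$, is
{\em tempered} if $\|p(\sigma)\|\le\|p(\reg)\|$ for all $p$.
\begin{enumerate}
\item A representation induced from an amenable subgroup is tempered. The tensor
product of a tempered representation with any unitary representation is
tempered (Fell's absorption principle).
\item A representation is tempered if it has a cyclic vector whose matrix
coefficient lies in $\ell^{2+\epsilon}$ for all $\epsilon>0$ \cite{chh}.
\item Let $(u_i)$, $(v_i)$ be finite families of unitaries in two
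$C^*$-algebras. If
$\|a_0\otimes1+\sum a_i\otimes u_i\|=\|a_0\otimes1+\sum a_i\otimes v_i\|$ for all
matrices $a_i$ of all sizes, then $u_i\mapsto v_i$ extends to an isomorphism of
the $C^*$-algebras that they generate \cite{pisier}.
\item For positive semidefinite matrices $X,Y$ and an integer $\beta\ge1$, we
have $\tr(X^{1/2}YX^{1/2})^\beta\le\tr(X^\beta Y^\beta)$ \cite{lt}.
\end{enumerate}

\section{Pencils on the Tree}

Let $c=(c_s)_{s\in\Pi}$ be $k\times k$ matrices with $c_{s^{-1}}=c_s^*$ and
$\|c_s\|<1$. For a reduced word $w=s_1\cdots s_j$, set
$c(w)=c_{s_1}\cdots c_{s_j}$. Define
$$
H_c=1+\sum_{s\in\Pi}(1-c_sc_s^*)^{-1}\bigl(c_sc_s^*\otimes1-c_s\otimes s\bigr).
$$
As formal series,
\begin{equation}\label{eq:formal}
H_c\sum_{w\in\Gamma}c(w)\otimes w=1.
\end{equation}
Indeed, consider the coefficient of $w$. If $w$ does not begin with $s$, then
$c(s^{-1}w)=c_s^*c(w)$, and the term indexed by $s$ contributes zero. If $w$
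begins with $s$, then $c_sc(s^{-1}w)=c(w)$, and that term contributes $-c(w)$.

It is useful to write $H_c$ as a sum over edges. For an edge $f$ labelled $s$
from $x$ to $x'$, let $E_f\psi=(\psi(x'),\psi(x))\in\C^{2k}$, and let
$$
K_f=\begin{pmatrix}1&c_s\\ c_s^*&1\end{pmatrix}^{-1}.
$$
Inverting the block matrix shows that
\begin{equation}\label{eq:edges}
H_c(G)=1+\sum_f E_f^*(K_f-1)E_f ,
\end{equation}
with one term for each undirected edge; the term does not depend on the
orientation. Differentiating, we get
\begin{equation}\label{eq:derivative}
D:=\frac{d}{du}H_{uc}(G)\Big|_{u=1}=\sum_fE_f^*(K_f^2-K_f)E_f .
\end{equation}

Say that $c$ is {\em $\epsilon$-admissible} if $\|c_s\|\le1-\epsilon$,
$H_c(\reg)\ge\epsilon$, and $\sum_w\|c(w)\|^2<\infty$. By (\ref{eq:formal}), the
inverse of $H_c(\reg)$ then has coefficients $c(w)$. In particular, its block at
the two ends of an edge $f$ is $K_f^{-1}$.

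\begin{lemma}\label{lm:normal}
Let $H$ be a pencil with $\epsilon\le H(\reg)\le1/\epsilon$, and let $g$ be the
coefficient of $e$ in $H(\reg)^{-1}$. Then $\epsilon\le g\le1/\epsilon$, and
$g^{1/2}Hg^{1/2}=H_c$ for an $\epsilon^2$-admissible $c$.
\end{lemma}
\proof The bounds on $g$ are clear. Replace $H$ with $g^{1/2}Hg^{1/2}$, whose
spectrum in $\reg$ lies in $[\epsilon^2,\epsilon^{-2}]$. Its inverse, $X$, has
entries $X(x,y)=\gamma(xy^{-1})$ with $\gamma(e)=1$. The compression of $H(\reg)$
to the complement of a vertex $z$ has inverse $X(x,y)-X(x,z)X(z,y)$. This
vanishes when $z$ separates $x$ from $y$. Hence $\gamma(w)=c(w)$, where
$c_s=\gamma(s)$. The compression of $X$ to an edge is at least $\epsilon^2$, so
$\|c_s\|\le1-\epsilon^2$. Finally (\ref{eq:formal}) gives $H_c(\reg)X=1$, so
$H=H_c$.
\proofbox

\begin{lemma}\label{lm:schur}
Let $c$ be $\epsilon$-admissible, $0\le u\le1$, and $\rho$ a unitary
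representation. Write $X=H_c(\pi_u\otimes\rho)$ in blocks according to
$\ell^2(\Gamma)=\C\delta_e\oplus\delta_e^\perp$. Then $X_{11}\ge\epsilon$, and
\begin{equation}\label{eq:schur}
X_{00}-X_{01}X_{11}^{-1}X_{10}=H_{uc}(\rho).
\end{equation}
\end{lemma}
\proof The compression of $\pi_u(s)$ to $\delta_e^\perp$ is an affine function of
$u$. At $u=0$ it is a compression of $\reg$. At $u=1$ it is the action of
$\Gamma$ on the antisymmetric functions on the directed edges of the tree, which
is tempered since edge stabilizers are finite. So $X_{11}$ is a convex
combination of two operators that are at least $\epsilon$.

For $z\ge0$, apply Lemma~\ref{lm:normal} to $H_c+z$, obtaining $g_z$ and $c_z$.
These are real analytic in $z$, with $g_0=1$ and $c_0=c$. Let $\Sigma_z$ be the
Schur complement of $X+z$, formed as in (\ref{eq:schur}). We claim that
$g_z^{1/2}\Sigma_zg_z^{1/2}=H_{uc_z}(\rho)$. Both sides are real analytic, so it
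suffices to check this for large $z$. Then $c_z$ is small, and the series in
(\ref{eq:formal}) converges absolutely in every unitary representation. The
inverse of the left side is the $00$ block of $H_{c_z}(\pi_u\otimes\rho)^{-1}$.
By (\ref{eq:haagerup}) this block is $\sum_wu^{|w|}c_z(w)\otimes\rho(w)$, which
is the inverse of the right side.
\proofbox

\begin{corollary}\label{co:compare}
If $c$ is $\epsilon$-admissible, then so is $uc$ for $0\le u\le1$. Also there is
a $C=C(d,k,\epsilon)$ with the following property. If
$\eta=\ms H_c(\pi_u\otimes\rho)$ is positive, then $\ms H_{uc}(\rho)\ge\eta$; if
in addition $\eta<1/C$, then $\ms H_{uc}(\rho)\le C\eta$.
\end{corollary}
\proof A Schur complement of an operator that is at least $\eta>0$ is at least
$\eta$. Taking $\rho=\reg$ gives the first statement. For the last, note that
$X=L^*\bigl(H_{uc}(\rho)\oplus X_{11}\bigr)L$, where $L$ is block triangular and
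$\|L^{\pm1}\|$ is bounded in terms of $d,k,\epsilon$.
\proofbox

Suppose that $W$ is a set of vertices in $G$, and that each component of the
graph induced on $W$ has at most one cycle. The {\em completion} of $W$ is the
$d$-regular graph, $\widehat G$, obtained from this induced graph by attaching
infinite trees, with the labels extended in the only possible way.

\begin{lemma}\label{lm:completion}
If $c$ is $\epsilon$-admissible, then $H_c(\widehat G)\ge\epsilon$.
\end{lemma}
\proof The graph $\widehat G$ comes from an action of $\Gamma$ with cyclic
stabilizers, so its representation is tempered. In the unlabelled case, first
colour the edges of $\widehat G$ properly with $d$ colours, starting with the
cycles. This makes it the graph of an action of a free product of $d$ groups of
order two.
\proofbox

\section{Tangles}

With $R_n$ as in Definition~\ref{de:untangled}, set
$$
R=\bigl\lfloor\tfrac13\min\bigl(R_n,(\log\log n)^2\bigr)\bigr\rfloor,\qquad
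m=\lfloor R/100\rfloor .
$$
Then $m/\log\log n\to\infty$, while $C^R=n^{o(1)}$ for each constant $C$.

In this paper a {\em tangle} is a connected subgraph that has at most $R$ edges,
and more edges than vertices. A cycle is {\em short} if its length is at most
$3R$. Let $\cs$ be the set of graphs with no tangle and at most $n^{2/5}$ short
cycles. The initial graph lies in $\cs$, and has at most $n^{1/3}$ short cycles.

An edge is {\em marked} if it is within distance $3R$ of a short cycle. A pair of
edges is {\em exceptional} if both are marked, or if they are within distance
$3R$ of each other. A graph in $\cs$ has at most $n^{2/5+o(1)}$ marked edges, so
each edge lies in at most $n^{2/5+o(1)}$ exceptional pairs.

\begin{lemma}\label{lm:tangles}
Let $G\in\cs$. Switching $f_1,f_2$ can create a short cycle only if the pair is
exceptional, and can create a tangle only if both edges are marked. For fixed
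$t$, with probability $1-o(1)$ the chain stays in $\cs$ during $[0,t]$.
\end{lemma}
\proof Delete the new edges from a new short cycle. What remains is one or two
paths of $G$ between ends of $f_1,f_2$. Either some path joins $f_1$ to $f_2$, or
each $f_i$ lies on a short cycle of $G$.

Let $\psi$ be a new tangle, and $\psi_0\subset G$ the result of deleting its new
edges. First suppose that $f_1,f_2$ are at distance more than $R$. Then $\psi_0$
splits into a part attached to $f_1$ and a part attached to $f_2$. If $\psi$ used
both new edges, then adding $f_i$ to the $i$-th part would give two connected
subgraphs of $G$ with the same total numbers of vertices and edges as $\psi$. One
of them would be a tangle. So $\psi$ uses one new edge, which is a bridge.
Neither side of the bridge is a tangle, so each side contains a cycle. Thus both
$f_i$ are marked.

Now suppose that the distance is at most $R$. The union of $\psi_0$, $f_1$, $f_2$
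and a shortest path from $f_1$ to $f_2$ is connected and has at most $3R$ edges.
It is not a tree, since a switching in a tree creates at most one cycle. Again
both $f_i$ are marked.

While the chain is in $\cs$, pairs of marked edges are switched at total rate at
most $n^{-1/5+o(1)}$. Exceptional pairs are switched at total rate at most
$n^{o(1)}$, and each such switching creates at most $n^{o(1)}$ short cycles.
Markov's inequality gives the last statement.
\proofbox

Call a set of vertices {\em thin} if its $(m+1)$-neighbourhood induces a graph
with at most one cycle in each component. Let $Y$ be the set of vertices within
distance $2m$ of a cycle of length at most $3m$. If $G\in\cs$, then $Y$ is thin,
and so is the set of ends of any two edges. Indeed, a failure would give a
connected subgraph with two cycles and at most $20m$ edges. Also $|Y|=o(n)$.

Call a pair of edges {\em generic} if it is not exceptional and neither edge has
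both ends in $Y$. The $(m+1)$-neighbourhoods of the edges of a generic pair are
two trees with no edge between them. Switching a generic pair is never ignored,
and keeps the graph in $\cs$.

For an ordered pair $f_1,f_2$ from one class, let
$E\psi=(E_{f_1}\psi,E_{f_2}\psi)$. We write $\sum$ for a sum over such pairs,
{\em each weighted by its rate}. For $G\in\cs$ and $\psi\in\C^k\otimes\C^n$, the
counts above give
\begin{equation}\label{eq:counts}
\sum\|E\psi\|^2=d\|\psi\|^2,\qquad
\sum_{\rm not\ generic}\|E\psi\|^2\le d\|1_Y\psi\|^2+o(1)\|\psi\|^2 .
\end{equation}

\section{A Single Switching}

Let $c$ be $\epsilon$-admissible, and $G\in\cs$. Let $\bH$ be the operator that
equals $H_c(G)$ on the orthogonal complement of the constant functions, and
equals the identity on the constant functions. Throughout this section we assume
that
$$
\bH\ge\kappa
$$
for a fixed $\kappa>0$, and we set $B=\bH^{-1}$. Constants $C,C_1,\ldots$ depend
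on $d,k,\epsilon$, but {\em not} on $\kappa$. Terms $o(1)$ may depend on
$\kappa$, and are uniform in $G$ and $c$. Fix $M=M(d,k,\epsilon)\ge2$ that bounds
the norm of $H_c$ in every unitary representation.

Let $P$ be the spectral projection of $\bH$ onto $(0,\epsilon/2]$, and $Q=1-P$.
The range of $P$ is orthogonal to the constants, and $\|QB\|\le2/\epsilon$.

\begin{lemma}\label{lm:flat}
If $W$ is thin, then $\|P1_W\|\le\delta$, where
$$
\delta=\Bigl(\frac{M-\epsilon}{M-\epsilon/2}\Bigr)^m=o(1/\log n).
$$
\end{lemma}
\proof If $\psi$ is supported on $W$, then $(M-H_c)^m\psi$ is the same in $G$ as
in the completion of the $(m+1)$-neighbourhood of $W$. By
Lemma~\ref{lm:completion},
\begin{equation}\label{eq:local}
\|(M-H_c(G))^m\psi\|\le(M-\epsilon)^m\|\psi\|.
\end{equation}
On the range of $P$ we have $M-H_c(G)\ge M-\epsilon/2$, and $P$ commutes with
$H_c(G)$.
\proofbox

Consider a pair $f_1,f_2$ from one class. Let $K=K_{f_1}\oplus K_{f_2}$, a matrix
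indexed by the four ends. Let $K'$ be the corresponding matrix when the ends are
paired by the two new edges. Set
$$
T_*=K-K(K')^{-1}K .
$$

\begin{lemma}\label{lm:switch}
Suppose that switching $f_1,f_2$ takes $G$ to a different graph, $G'\in\cs$, with
operator $\bH'$. For large $n$, $\bH'$ is positive definite, and its inverse is
$$
B'=B-BE^*TEB
$$
for a self-adjoint $T$ with $\|T\|\le C$. If the pair is generic, then
$T=T_*+o(1)$.
\end{lemma}
\proof Put $V=K'-K$. By (\ref{eq:edges}), $H_c(G')=H_c(G)+E^*VE$. The two
operators agree on the constants, so also $\bH'=\bH+E^*VE$.

The $(m+1)$-neighbourhood of the four ends is the same set in $G$ and $G'$, and
has a completion in each. The same trees are attached in both. So the two
completions have operators $\widehat H$ and $\widehat H'=\widehat H+E^*VE$, both
at least $\epsilon$. For $0\le z\le M$, let
$$
g=E(\bH+z)^{-1}E^*,\quad \widehat g=E(\widehat H+z)^{-1}E^*,\quad
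\widehat g'=E(\widehat H'+z)^{-1}E^* .
$$
We claim that $g=\widehat g+o(1)$, uniformly in $z$. Use the identity
$$
\frac1{x+z}=\sum_{j<m}\frac{(M-x)^j}{(M+z)^{j+1}}
+\frac1{x+z}\Bigl(\frac{M-x}{M+z}\Bigr)^m .
$$
Replacing $\bH$ with $H_c(G)$ in $(M-\bH)^jE^*$, for $j\le m$, costs at most
$C^m/\sqrt n$. After this replacement the polynomial terms agree with those for
$\widehat H$. By (\ref{eq:local}) the two remainders are at most
$C(\kappa^{-1}+1)(1-\epsilon/M)^m+o(1)$. This proves the claim.

The resolvent identity gives $(1+V\widehat g)^{-1}=1-V\widehat g'$, which has
norm at most $C$. So $1+Vg$ is invertible, with inverse $1-V\widehat g'+o(1)$.
Therefore $\bH'+z$ is invertible for all $z\in[0,M]$. Since $\bH'\ge-M$, it is
positive definite.

Now take $z=0$. The formula for $B'$ holds with
$$
T=(1+Vg)^{-1}V=V-V\widehat g'V+o(1).
$$
For a generic pair, the two new edges lie in different components of the
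completion, and these components are trees. Hence $\widehat g'=(K')^{-1}$, and
$V-V(K')^{-1}V=T_*$.
\proofbox

Set $T=0$ for a switching that does not change $G$, or that leaves $\cs$. The
next lemma is the cancellation on which the paper rests. Recall $D$ from
(\ref{eq:derivative}).

\begin{lemma}\label{lm:cancel}
If $\psi$ is orthogonal to the constants, then
$$
\Bigl|\ip{\psi}{D\psi}+\sum\ip{E\psi}{TE\psi}\Bigr|
\le C\|1_Y\psi\|^2+o(1)\|\psi\|^2 .
$$
\end{lemma}
\proof By Lemma~\ref{lm:switch} and (\ref{eq:counts}), it suffices to show that
the left side vanishes when $T$ is replaced with $T_*$ for every pair.

The two ends of $f_i$ belong to different new edges, so the block of $(K')^{-1}$
at $f_i$ is the identity. Thus the block of $T_*$ at $f_i$ is
$K_{f_i}-K_{f_i}^2$. Each undirected edge has two orientations and can come first
or second in a pair, each of these at total rate $1/4$. By
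(\ref{eq:derivative}), the diagonal blocks therefore contribute
$-\ip{\psi}{D\psi}$.

The off-diagonal blocks of $T_*$ depend only on the class. They contribute zero,
because the sum of $E_f\psi$ over the edges $f$ of a class is zero.
\proofbox

\section{A Barrier Lemma}

Fix $t>0$ and an $\epsilon$-admissible $c$, and run either chain from an
untangled $G_0$. For $0\le\tau\le t$, let $\bH_\tau$ be the operator of
Section~5 formed from the graph $G_\tau$ and the coefficients $e^{\tau-t}c$.
These coefficients are $\epsilon$-admissible by Corollary~\ref{co:compare}.
Between switchings, $d\bH_\tau/d\tau=D$ on the complement of the constants, where
$D$ is formed from the current graph and coefficients. Constants may now also
depend on $t$.

\begin{lemma}\label{lm:barrier}
Fix $0<\eta\le\eta'<1$, and suppose that $\bH_0\ge\eta$ for all large $n$.
\begin{enumerate}
\item[(a)] With probability $1-o(1)$, we have $\bH_\tau\ge\eta/C$ for all
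$\tau\in[0,t]$.
\item[(b)] If also $\ms\bH_0\le\eta'$, then with probability at least
$1-C\eta'^2-o(1)$, the operator $H_c(G_t)$ has an eigenvalue at most $2\eta'$ on
the complement of the constants.
\end{enumerate}
\end{lemma}
\proof Let $\kappa\in(0,\eta)$ be a constant, chosen below. Stop the chain when
it leaves $\cs$, or when $\ms\bH_\tau\le\kappa$. By Lemma~\ref{lm:switch} and
continuity, $\bH_\tau$ is still positive definite when it stops for the second
reason.

(a) Let $\beta=\lceil7\log n\rceil$ and
$$
\Phi=\tr B^\beta,\qquad B=\bH_\tau^{-1}.
$$
Set $\Phi=0$ once the chain leaves $\cs$; this can only lower its drift. We claim
that, before the stopping time, the drift of $\Phi$ is at most
\begin{equation}\label{eq:drift}
C\beta\,\Phi+C^\beta .
\end{equation}

Write $a=\|B\|\in[1,1/\kappa]$ and $B_P=PB$. Consider a switching as in
Lemma~\ref{lm:switch}, and let $\Delta=B'-B=-BE^*TEB$. We have $QB'Q\le C_1Q$,
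and
$$
P\Delta Q+Q\Delta P\le\frac2a\,P\Delta Q\Delta P+\frac a2\,Q .
$$
Hence
\begin{equation}\label{eq:blocks}
0<B'\le B_P^{1/2}(1+Z)B_P^{1/2}+\Bigl(C_1+\frac a2\Bigr)Q,
\end{equation}
where
$$
Z=B_P^{1/2}E^*\Bigl(-T+\frac2a\,T'\Bigr)EB_P^{1/2},\qquad
T'=TEBQBE^*T,\quad \|T'\|\le C .
$$
The two terms on the right of (\ref{eq:blocks}) act on orthogonal subspaces.

By Lemma~\ref{lm:flat}, $\|EB_PE^*\|\le4\delta^2/\kappa=o(1/\beta)$. It follows
that
$$
\|Z\|=o(1/\beta),\qquad Z^2\le o(1/\beta)\,B_P^{1/2}E^*EB_P^{1/2},
$$
and that $(1+Z)^\beta\le1+\beta Z+\beta^2Z^2$. Also
$C_1+a/2\le\max(3a/4,3C_1)$, and $a^\beta\le\Phi$. Take the trace of the
$\beta$-th power in (\ref{eq:blocks}), and use Fact~4 of Section~2. We get
\begin{align*}
\tr(B')^\beta-\Phi\le{}&-\beta\tr\bigl(B_P^{\beta+1}E^*TE\bigr)
+\beta\Bigl(\frac Ca+o(1)\Bigr)\tr\bigl(B_P^{\beta+1}E^*E\bigr)\\
&+kn\bigl((3/4)^\beta\Phi+(3C_1)^\beta\bigr).
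\end{align*}
Between switchings,
$$
\frac{d\Phi}{d\tau}\le-\beta\tr\bigl(B_P^{\beta+1}D\bigr)+C^\beta .
$$
Here and below, powers of $n$ and $\beta$ are absorbed into $C^\beta$.

Sum the first bound over the switchings, with their rates, and add the second.
Apply Lemma~\ref{lm:cancel} to each unit eigenvector, $\psi$, of $B$ in the range
of $P$; by Lemma~\ref{lm:flat}, $\|1_Y\psi\|\le\delta$. The terms containing $T$
and $D$ then add up to at most
$o(\beta)\tr B_P^{\beta+1}\le o(\beta)\Phi/\kappa$. By (\ref{eq:counts}), the
terms containing $E^*E$ add up to at most
$$
d\beta\Bigl(\frac Ca+o(1)\Bigr)\tr B_P^{\beta+1}\le\bigl(dC+o(1)\bigr)\beta\,\Phi .
$$
The total rate is $nd/4$, and $n^2(3/4)^\beta\le1$. This proves
(\ref{eq:drift}) for $n$ large in terms of $\kappa$, with $C$ independent of
$\kappa$.

Initially $\Phi\le kn\eta^{-\beta}$. By (\ref{eq:drift}) and Gronwall's
inequality, the stopped process has expectation at most $(C_2/\eta)^\beta$ at
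time $t$, for some $C_2\ge1$. Choose $\kappa=\eta/(2C_2)$. If the chain stops for
the second reason, then $\Phi\ge\kappa^{-\beta}$, which has probability at most
$2^{-\beta}$. With Lemma~\ref{lm:tangles}, this proves (a).

(b) Let $\psi$ be a unit eigenvector for the least eigenvalue of $\bH_0$. It is
orthogonal to the constants. Follow $q(\tau)=\ip{\psi}{B\psi}$ up to the same
stopping time, leaving $q$ unchanged at a jump out of $\cs$. Its drift is
$$
-\ip{B\psi}{DB\psi}-\sum\ip{EB\psi}{TEB\psi}.
$$
We have $\|B\psi\|\le1/\kappa$ and $\|1_YB\psi\|\le\delta/\kappa+2/\epsilon$. So
by Lemma~\ref{lm:cancel} the drift is at most $C$ in absolute value.

The squared jumps of $q$ accumulate at rate at most
$$
C\sum\|EB\psi\|^4\le8C\sum\bigl(\|EPB\psi\|^4+\|EQB\psi\|^4\bigr).
$$
Now $\|EPB\psi\|\le2\delta/\kappa$ and $\|QB\psi\|\le2/\epsilon$. By
(\ref{eq:counts}), this rate is bounded by a constant independent of $\kappa$.

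Therefore the total change in the stopped process has second moment at most $C$.
Since $q(0)\ge1/\eta'$, Chebyshev's inequality and (a) give $q(t)\ge1/(2\eta')$
with probability at least $1-C\eta'^2-o(1)$.
\proofbox

\section{Finishing the Proofs of the Main Theorems}

Throughout this section $u=e^{-t}$.

\medskip\noindent{\bf Proof of Theorem~\ref{th:graphs}}\ \
The argument applies to both chains. Let $A$ be the adjacency matrix. A real
scalar, $c$, with $0<c<1/\sqrt{d-1}$ is admissible for some $\epsilon>0$, and
$$
H_c=\frac{c}{1-c^2}\bigl(F(1/c)-A\bigr).
$$
Passing to a subsequence, assume that $\mu(G_0)\to\mu$, and let
$\nu=\max(u\mu,\sqrt{d-1})$.

If $1/c>\nu$, then $1/(uc)>\mu$. So $H_{uc}(G_0)$ is bounded below by a positive
constant on the complement of the constants. By Lemma~\ref{lm:barrier}(a),
$\lambda_2(G_t)<F(1/c)$ with high probability. This is the upper bound.

If $\nu=\sqrt{d-1}$, the lower bound is that of Alon and Boppana. Otherwise take
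$1/c=\nu+\eta$, for small $\eta>0$. The admissibility constant of $c$ can be taken
independent of $\eta$. Since $F'(\mu)>0$, for large $n$ the least eigenvalue of
$\bH_0$ lies between two positive constant multiples of $\eta$. By
Lemma~\ref{lm:barrier}(b), $\lambda_2(G_t)\ge F(\nu)-C\eta$ with probability at
least $1-C\eta^2-o(1)$. Let $\eta\to0$.

For $\lambda_n$, use negative $c$. (When $\nu=\sqrt{d-1}$, the bound
$\lambda_n\le-2\sqrt{d-1}+o(1)$ comes from a test vector in a ball of $G_t$ that
is a tree.)
\proofbox

\begin{proposition}\label{pr:pencils}
In the setting of Theorem~\ref{th:strong}, for every pencil, $H$,
$$
\ms H(U_t^\circ)-\ms H(\pi_u\otimes U_0^\circ)\to0\quad\mbox{in probability.}
$$
\end{proposition}
\proof Passing to a subsequence, assume that
$\ms H(\pi_u\otimes U_0^\circ)\to h$. By (\ref{eq:contains}),
$h\le h_0:=\ms H(\reg)$. For small $\eta>0$, Lemma~\ref{lm:normal} writes
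$H-h+\eta$, up to congruence, as $H_c$.

For large $n$, the operator $H_c(\pi_u\otimes U_0^\circ)$ is bounded below by a
positive constant. By Corollary~\ref{co:compare}, so is $H_{uc}(U_0^\circ)$.
Lemma~\ref{lm:barrier}(a) shows that $H_c(U_t^\circ)$ is positive definite with
high probability. That is, $\ms H(U_t^\circ)>h-\eta$.

For the other inequality, first suppose that $h=h_0$. By
Lemma~\ref{lm:tangles}, with high probability the graph of $U_t$ has a ball of
radius $m$ that is a tree. A fixed finitely supported test vector for $H(\reg)$
can be placed in this ball, and its projection onto the constants is $o(1)$.
Hence $\ms H(U_t^\circ)\le h_0+o(1)$.

If $h<h_0$, then the constants in Lemma~\ref{lm:normal} can be taken independent
of $\eta$. By Corollary~\ref{co:compare}, for small $\eta$ and large $n$ the
number $\ms H_{uc}(U_0^\circ)$ lies between two positive constant multiples of
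$\eta$. Lemma~\ref{lm:barrier}(b) gives $\ms H(U_t^\circ)\le h+C\eta$ with
probability at least $1-C\eta^2-o(1)$. Let $\eta\to0$.
\proofbox

\noindent{\bf Proof of Theorem~\ref{th:strong}}\ \
If $x=a_e\otimes1+\sum a_s\otimes s$ has arbitrary matrix coefficients, then in
any representation $\|x\|$ is minus the bottom of the spectrum of the pencil
$\bigl(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\bigr)$. So
Proposition~\ref{pr:pencils} proves the theorem for every such $x$.

Any sequence of values of $n$ has a subsequence along which this convergence
holds almost surely for all $x$ with entries in ${\mathbb Q}(i)$, and hence for
all $x$. Fix such an outcome, and any non-principal ultrafilter on the
subsequence. The images of $\Pi$ under $U_t^\circ$ and under
$\pi_u\otimes U_0^\circ$ give two families of unitaries in the corresponding
$C^*$-ultraproducts. They satisfy the hypothesis of Fact~3 of Section~2. Hence
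$\|p(U_t^\circ)\|-\|p(\pi_u\otimes U_0^\circ)\|$ tends to zero along the
ultrafilter. The ultrafilter was arbitrary, so this difference tends to zero
almost surely along the subsequence. Convergence in probability follows.
\proofbox

\noindent{\bf Proof of Corollary~\ref{co:threshold}}\ \
If $u\le1/\sqrt{d-1}$, then $u^{|w|}$ lies in $\ell^{2+\epsilon}(\Gamma)$ for
every $\epsilon>0$. By Facts~1 and~2, $\pi_u\otimes U_0^\circ$ is tempered. With
(\ref{eq:contains}), this gives $\|p(\pi_u\otimes U_0^\circ)\|=\|p(\reg)\|$. If
$U_0$ is intransitive, then $\mu(G_0)=d-1$. For $u>1/\sqrt{d-1}$ we then have
$\lambda_2(G_t)\to F(u(d-1))>2\sqrt{d-1}$.
\proofbox

Finally we justify the remark on stationary chains. Explore a ball of radius
$r=\lfloor(\log\log n)^2\rfloor$ in a uniformly random action, or in the
configuration model. It contains a cycle with probability $O(d^{2r}/n)$, and more
than one with probability $O(d^{4r}/n^2)$. So these graphs are untangled with
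high probability. The same holds for uniform simple graphs, since the
configuration model is simple with probability bounded away from zero. Condition
on the initial state and take $t=\frac12\log(d-1)$. The state at time $t$ is
again uniform, and we obtain the theorems of Friedman and of Bordenave and
Collins.

\section{Closing Remarks}

\paragraph{The girth hypothesis:} It is needed only in Lemma~\ref{lm:flat}, in
full strength, to make $\delta$ small compared with $1/\beta$. It is nevertheless
of the right order.

\begin{proposition}\label{pr:girth}
There are $d$-regular graphs, $G_0$, of girth at least $c_d\log\log n$, with
$c_d>0$, such that for each fixed $t$ we have $\lambda_2(G_t)=d$ with high
probability.
\end{proposition}
\proof Let $G_0$ be a disjoint union of copies of a graph with
$N\asymp\sqrt{\log n}$ vertices and girth of order $\log N$; such graphs exist by
\cite{es}. A given set of $j$ edges is selected at total rate $j(1-j/(nd))$. So a
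given copy is untouched at time $t$ with probability
$(1+o(1))e^{-tNd/2}=n^{-o(1)}$. Two given copies are both untouched with $1+o(1)$
times the square of this probability. By Chebyshev's inequality, with high
probability some copy is untouched.
\proofbox

\paragraph{The other outliers:} For the labelled chain,
Theorem~\ref{th:strong} shows that the spectra of $A(U_t^\circ)$ and
$A(\pi_u\otimes U_0^\circ)$ are at Hausdorff distance $o(1)$. By
(\ref{eq:schur}), the latter spectrum, outside $[-2\sqrt{d-1},2\sqrt{d-1}]$,
consists exactly of the numbers $F(u\mu)$ such that $F(\mu)$ is an eigenvalue of
$A(U_0^\circ)$ and $|u\mu|>\sqrt{d-1}$. So all outliers obey the same law.

\paragraph{Limit points:} Starting from a disconnected graph and varying $t$, we
see that every number in $[2\sqrt{d-1},d]$ is a limit of second eigenvalues of
$d$-regular graphs. This was first proved by Dong and McKenzie \cite{dm}.

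\paragraph{Other kinds of noise:} Kunisky and Yu \cite{ky} perturb a graph by
deleting a set of edges and rematching all the free ends at once. We expect the
same formulas for that model, with $u$ the fraction of edges kept. Our proof does
not cover it as written.

\paragraph{Cayley graphs:} The analogue of Alon's conjecture for random Cayley
graphs of fixed degree is not reached by this method. We use the fact that one
switching affects a tiny fraction of the space, and this fails in the regular
representation of $S_n$.

\section*{Glossary}
\begin{description}
\item[admissible:] coefficients $c$ for which $H_c$ is positive on the tree, with
inverse $\sum c(w)\otimes w$; Section~3.
\item[$\bH$, $B$, $P$:] $H_c(G)$ with the constants made harmless, its inverse,
and the projection onto its outlying eigenvectors; Section~5.
\item[generic pair:] two distant edges with tree-like neighbourhoods, whose
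switching stays in $\cs$; Section~4.
\item[pencil:] a self-adjoint linear polynomial with matrix coefficients;
Section~2.
\item[$\cs$:] the graphs with no tangle and few short cycles; Section~4.
\item[thin:] a set whose neighbourhood has at most one cycle per component;
Section~4.
\end{description}

\end{document}
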